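\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,euscript,theorem}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
{\theorembodyfont{\rmfamily} \newtheorem{remark}[theorem]{Remark} }
\newenvironment{proof}{{\bf Proof.}}{\hfill\fbox{}\par\vspace{.2cm}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\pd}{\partial}
\newcommand{\hk}{\hat{k}}
\newcommand{\bchi}{\boldsymbol{\chi}}
\newcommand{\bnu}{\boldsymbol{\nu}}
\newcommand{\sE}{\EuScript{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
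\newcommand{\les}{\lesssim}
\newcommand{\jy}{\langle y\rangle}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\renewcommand{\Im}{\mathop{\mathrm{Im}}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{Density of Finite Time Blow-up for the\\ Equivariant Schr\"odinger Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Schr\"odinger flow from $\R^2$ to $\Sp^2$ for $1$-equivariant maps of degree one, with no restriction on the energy. We prove that the smooth data which blow up in finite time are dense. Every map in this class can be changed so as to produce a singularity, by an amount which is arbitrarily small in the energy norm and in any finite number of higher homogeneous Sobolev norms. The proof rests on a scale-invariant space-time bound for all smooth solutions in the class, which comes from a bounded, almost monotone functional.
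\end{abstract}

\tableofcontents

\section{Introduction and main result}
\label{sec:intro}

This paper concerns singularities of the Schr\"odinger flow
\begin{equation}\label{eq:sm}
 u_t=u\times\Delta u,\qquad u(x,0)=u_0(x),
\end{equation}
for maps $u:\R^2\times\R^+\to\Sp^2\subset\R^3$. It is the undamped Landau--Lifshitz equation of an isotropic ferromagnet. The scaling $u\mapsto u(\mu x,\mu^2t)$ preserves both the equation and its conserved energy
\[
 \sE(u)=\frac12\int_{\R^2}|\nabla u|^2\,dx .
\]

Let $\hk=(0,0,1)$ and $Rv=\hk\times v$. For an integer $m\neq0$, the $m$-equivariant maps which join the two poles form the class
\[
 \Sigma_m=\big\{u=e^{m\theta R}v(r)\ \big|\ \sE(u)<\infty,\ v(0)=-\hk,\ v(\infty)=\hk\big\},
\]
where $(r,\theta)$ are polar coordinates. The least energy in $\Sigma_m$ is $4\pi|m|$, and the minimizers are harmonic maps. For $m=1$ their profiles are
\[
 h^{s,\alpha}(r)=e^{\alpha R}h(r/s),\qquad
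 h=(h_1,0,h_3)=\Big(\frac{2r}{r^2+1},\,0,\,\frac{r^2-1}{r^2+1}\Big),
\]
with $s>0$ and $\alpha\in\R$.

Gustafson, Kang and Tsai \cite{GKT1} asked whether finite energy solutions can blow up. They showed that, in $\Sigma_m$ and for energy near $4\pi|m|$, a singularity forms only through the collapse of the length scale of the nearest harmonic map. No such collapse takes place in finite time if $|m|\ge3$ \cite{GKT2,GNT} or $|m|=2$ \cite{BPT}. For $|m|\ge3$ and larger energies, Yin \cite{Y} constructed towers of bubbles which concentrate in infinite time. Solutions of small energy are global, with or without symmetry \cite{CSU,BIKT1}, and so are $1$-equivariant solutions of energy less than $4\pi$ \cite{BIKT2}.

The class $\Sigma_1$ is different. Bejenaru and Tataru \cite{BT} proved that its harmonic maps are unstable in $\dot H^1$. Solutions which blow up in finite time were constructed by Merle, Rapha\"el and Rodnianski \cite{MRR}, by Perelman \cite{P}, and by Jendrej, Xu, Yuan and Zhao \cite{JXYZ}. All of these are carefully prepared perturbations of a harmonic map, and the data in \cite{MRR,JXYZ} form families of positive codimension. The constructions do not say where else in $\Sigma_1$ singular solutions are to be found. We show that they are found near every point.

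Let $\Sigma^\infty$ be the set of $u\in\Sigma_1$ with $u-\hk\in H^k(\R^2)$ for all $k$. By the local theory \cite{SSB,M}, each $u_0\in\Sigma^\infty$ generates a unique maximal solution, with $u-\hk\in C([0,T(u_0));H^k)$ for all $k$. If $T(u_0)<\infty$, then $\|\nabla u(t)\|_{H^3}$ is unbounded as $t\to T(u_0)$. The solution remains in $\Sigma^\infty$. It conserves $\sE(u)$ and the {\it mass} $\|u-\hk\|_{L^2}^2=2\int(1-u_3)\,dx$.

\begin{theorem}\label{thm:main}
Let $k\ge0$ be an integer, and let $u_0\in\Sigma_1$ satisfy $\nabla u_0\in H^k(\R^2)$. For every $\delta>0$ there is $\tilde u_0\in\Sigma^\infty$ such that
\begin{equation}\label{eq:ball}
 \|\tilde u_0-u_0\|_{L^\infty}+\|\nabla(\tilde u_0-u_0)\|_{H^k}<\delta
\end{equation}
and $T(\tilde u_0)<\infty$.
\end{theorem}

The proof uses an a priori estimate. For $u\in\Sigma^\infty$, let $\psi\in\C$ be the coordinate of the tangent field $v_r-\frac1r\,v\times Rv$ in an orthonormal frame which is parallel along $v$. This function vanishes identically for the harmonic maps. In the variable $y=\log r$, put
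\begin{equation}\label{eq:N}
 \cN(u)=\iint_{|y-y'|\le2}|\psi(y)-\psi(y')|^2\,dy\,dy'+\int_\R(1-v_3)|\psi|^2\,dy .
\end{equation}
The time integral of $\cN$ along a solution is scale invariant.

\begin{theorem}\label{thm:bound}
For every $E_0$ there is $C_*$ such that, if $u_0\in\Sigma^\infty$ and $\sE(u_0)\le E_0$, then
\[
 \cQ(u_0):=\int_0^{T(u_0)}\cN(u(t))\,dt\le C_* .
\]
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Neither theorem restricts the size of the energy. By Theorem~\ref{thm:main}, the set of data in $\Sigma^\infty$ with global solutions has empty interior for the norm in \eqref{eq:ball}. So every global solution in this class is unstable to blow-up.
\item A reflection gives Theorem~\ref{thm:main} for $m=-1$. By the results quoted above it fails in $\Sigma_m$ for each $|m|\ge2$, and it fails for maps of degree zero. The norm also cannot be replaced by that of $H^{k+1}$, since small equivariant $H^1$ perturbations of $e^{\theta R}h$ give global solutions \cite{BT}.
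\item The proof is by contradiction, and gives no rate of blow-up. It leaves open whether the data with global solutions are dense as well, as the formal and numerical work \cite{BW} suggests.
\end{enumerate}
\end{remark}

Here is the idea. We perturb a solution by a wave of amplitude $\e$ and very long wavelength, and let the phase of the wave run around a circle. Theorem~\ref{thm:bound} provides data, close to $u_0$, for which the perturbed solutions are quiet at late times, and consist of one bubble and small radiation. The wave then imposes its own phase on the bubble. This produces a non-contractible loop of maps, which is impossible if all nearby solutions are smooth.

Several ingredients have earlier sources. The function $\psi$ and its equation come from \cite{CSU,GKT1}. Long waves cause the instability in \cite{BT}. A degree argument was used in \cite{BW} to show that certain families of solutions of the damped equation on a disc contain a member which blows up in finite or infinite time. The logarithmic gain in the definition of the length scale in Section~\ref{sec:flow} is modelled on \cite{MRR}. Theorem~\ref{thm:bound} starts from a virial identity for $\psi$, whose radial analogue was used by Gustafson and Koo \cite{GK}. The energy does not control the virial functional, so we replace it by a bounded one, built from the Zakharov--Shabat perturbation determinant in the variable $\log r$. That determinant was used to obtain a priori and local smoothing estimates for the one-dimensional cubic NLS in \cite{KT,KVZ,HKV}. It is not conserved here, but it has an explicit flux.

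Section~\ref{sec:maps} contains the estimates for a single map, and the definition of the functional. Both theorems are proved in Section~\ref{sec:flow}. The computation of the flux and a stability estimate are postponed to Section~\ref{sec:lemmas}.

\medskip
\noindent{\bf Remark on notation:} we fix a bound $E_0$ for the energy, and $A\les B$ means $A\le CB$ with $C$ depending on $E_0$. We write $A\approx B$ if $A\les B\les A$. Integrals and norms with no other indication are taken in $y\in\R$ with the measure $dy$, and $\jy=1+|y|$.

\section{Maps of arbitrary energy}
\label{sec:maps}

In this section $u=e^{\theta R}v\in\Sigma^\infty$ is a fixed map with $\sE(u)\le E_0$. We regard $v$ as a function of $r$ or of $y=\log r$, and write
\[
 a=v_3,\qquad w=v_1+iv_2,\qquad \bnu=v\times Rv=\hk-av,\qquad \bchi=v_y-\bnu .
\]
Let $\hat e$ be a unit tangent field along $v$ with $\hat e_y=-(v_y\cdot\hat e)v$. The {\it coordinate} of a tangent vector $\xi$ is $\xi\cdot\hat e+i\,\xi\cdot(v\times\hat e)$. A different choice of $\hat e$ multiplies all coordinates by one constant phase. Let $\nu$ and $\chi$ be the coordinates of $\bnu$ and $\bchi$. Then $\chi=e^y\psi$, $|\nu|^2=|w|^2=1-a^2$, and
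\begin{equation}\label{eq:ode}
 \nu_y=-a(\chi+\nu),\qquad a_y=|\nu|^2+\Re(\bar\nu\chi).
\end{equation}
Moreover $\sE(u)=\pi\int(|v_y|^2+|\nu|^2)=4\pi+\pi\int|\chi|^2$, so $v_y$, $\nu$ and $\chi$ are bounded in $L^2$. Since $u$ is smooth, $\psi$ and its $y$-derivatives are $O(e^{2y})$ as $y\to-\infty$, and $\psi\in H^1(\R)$.

Let $\psi_J$ denote the mean of $\psi$ over an interval $J$. If $J$ and $J'$ have length $\approx1$ and lie at distance $d$, we compare means along a chain of intervals and find
\begin{equation}\label{eq:chain}
 \|\psi\|_{L^2(J)}^2\les|\psi_{J'}|^2+(1+d)\,\cN .
\end{equation}

We measure the local size of $\chi$ in a weak norm:
\[
 n(y)=\sup\Big\{\Big|\int_I\bchi\,dy'\Big|\ :\ I\subset[y-1,y]\mbox{ an interval}\Big\}.
\]
This function is continuous and tends to $0$ at $\pm\infty$. On a unit interval the frame is bounded in $H^1$. So an integration by parts shows that $n(y)$ is comparable to the same supremum formed with $\chi$. Also, if $v$ and $\tilde v$ are two profiles and $J=[y-1,y]$, then
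\begin{equation}\label{eq:cont}
 \Big|\int_I\Phi\,(\bchi-\tilde\bchi)\Big|\les\|\Phi\|_{H^1(J)}\|v-\tilde v\|_{L^\infty(J)}
 \qquad\mbox{for intervals }I\subset J.
\end{equation}

\begin{lemma}\label{lem:close}
Suppose $\sup n\le\eta$, with $\eta$ small, and $v=(\cos\alpha,\sin\alpha,0)$ at $r=s$. Then $|w(r)|\les(s/r)^{1/2}+\eta$ for $r\ge s$, and $\|v-h^{s,\alpha}\|_{L^\infty}\to0$ as $\eta\to0$, uniformly in $u$.
\end{lemma}

\begin{proof}
By Gronwall's inequality, on each unit interval $v$ is within $C\eta$ of the solution of $V_y=\hk-V_3V$ which agrees with it at one endpoint. Hence $v$ follows $h^{s,\alpha}$ into fixed small caps around the two poles. Near $\hk$, the time-one map of this ODE contracts the distance to $\hk$ by a factor less than $e^{-1/2}$. The inverse map does the same near $-\hk$. The distances $d_j$ to the pole at successive unit steps therefore obey $d_{j+1}\le e^{-1/2}d_j+C\eta$, and both claims follow.
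\end{proof}

Next let $K$ be a large parameter. {\it Implicit constants do not depend on $K$ until it is fixed in the proof of Theorem~\ref{thm:bound}.} Split $\psi=Y+Z$, where
\[
 Y=K^2(K^2-\pd_y^2)^{-1}\psi,\qquad\mbox{and put}\quad X=e^yY,\quad \omega=1-a+|X|^2 .
\]
Since $X$ is the convolution of $\chi$ with $\frac K2e^{y-K|y|}$, we have
\begin{equation}\label{eq:X}
 \|X\|_{L^2}\les1,\qquad\omega\les K,\qquad \Big|\int_I(X-\chi)\Big|\les K^{-1/2}\quad\mbox{if }|I|\le1 .
\end{equation}
Define
\begin{align*}
 \cA&=\int|Y_y|^2+\omega|Y|^2+K^2|Z|^2,\\
 \cD&=\int|Y_y+(1-a)Y|^2+\tfrac14|X+2\nu|^2|Y|^2+K^2|Z|^2 .
\end{align*}
Clearly $\cN\les\cA$. An integration by parts and \eqref{eq:ode} give, for $y_0\le\infty$,
\begin{equation}\label{eq:square}
 \int_{-\infty}^{y_0}|Y_y+(1-a)Y|^2=(1-a)|Y|^2\Big|_{y_0}+\int_{-\infty}^{y_0}|Y_y|^2+\big(2(1-a)+\Re(\bar\nu\chi)\big)|Y|^2 .
\end{equation}
The next lemma says that $\cD$ controls $\cA$, up to the contribution of the innermost scale at which $\chi$ is not small.

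\begin{lemma}\label{lem:coercive}
Let $\eta$ be small, depending on $E_0$, and let $K\ge\eta^{-2}$. If $n\le2\eta$ on $(-\infty,y_0]$, then
\begin{equation}\label{eq:coercive}
 \int_{-\infty}^{y_0}|Y_y|^2+\omega|Y|^2\les\cD+\eta^4e^{-2y_0},
 \qquad\qquad \cA\les\cD+e^{-2y_0}.
\end{equation}
\end{lemma}

\begin{proof}
In \eqref{eq:square} use $|\nu||X|\le1-a+\frac12|X|^2$ and $|\chi-X||Y|^2=|X||Y||Z|$. For any upper limit $y_1\le\infty$ this gives
\begin{equation}\label{eq:c1}
 \int_{-\infty}^{y_1}|Y_y|^2+(1-a)|Y|^2\les\cD+\int_{-\infty}^{y_1}|X|^2|Y|^2 .
\end{equation}

For $j\ge0$ let $J_j=[y_0-j-1,y_0-j]$, $r_j=e^{y_0-j}$ and $d_j=\|Y_y\|_{L^2(J_j)}$. Let $m_j$ be the mean of $Y$ over $J_j$, and put $V=Y-m_j$ on $J_j$. By \eqref{eq:X}, the integral of $Y$ over any subinterval of $J_j$ is $O(\eta/r_j)$. Hence $|m_j|\les\eta/r_j$, and an integration by parts gives $\|V\|_{L^2(J_j)}^2\les\eta d_j/r_j$. We also have $\|V\|_{L^2(J_j)}\les1/r_j$. By the Gagliardo--Nirenberg inequality,
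\[
 r_j^2\int_{J_j}|V|^4\les r_j^2\,\|V\|_{L^2(J_j)}^3\,d_j\les\eta\,d_j^2 .
\]
The numbers $b_j=r_j^{1/2}|m_j|$ satisfy
\[
 b_j\le e^{-1/2}b_{j-1}+r_j^{1/2}|m_j-m_{j-1}|,\qquad
 r_j^2|m_j-m_{j-1}|^4\les\eta^2(d_j^2+d_{j-1}^2).
\]
So $\sum b_j^4\les\eta^4e^{-2y_0}+\eta^2\sum d_j^2$, by Young's inequality in $\ell^4$. Altogether,
\[
 \int_{-\infty}^{y_0}|X|^2|Y|^2=\int_{-\infty}^{y_0}e^{2y}|Y|^4\les\eta\int_{-\infty}^{y_0}|Y_y|^2+\eta^4e^{-2y_0}.
\]
With \eqref{eq:c1} this proves the first inequality. For the second, note that
\[
 \int_{y_0}^\infty|X|^2|Y|^2\les\sup_{y\ge y_0}|Y|^2\les\|Y\|_{L^2(y_0,\infty)}\|Y_y\|_{L^2}\les e^{-y_0}\cA^{1/2},
\]
and use \eqref{eq:c1} with $y_1=\infty$.
\end{proof}

We now construct the bounded functional. For $\ka\ge K$, the operators $(\ka\mp\pd_y)^{-1}$ map $L^2$ to $L^\infty$ with norm $(2\ka)^{-1/2}$. So if $K$ is large, the contraction principle in the unit ball of $L^\infty$ gives unique small solutions $\gamma,q\in H^1$ of
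\begin{equation}\label{eq:riccati}
 \gamma_y=\ka\gamma-\tfrac12(\chi+\bar\chi\gamma^2),\qquad q_y=-\ka q+\bar\chi(1+\gamma q).
\end{equation}
They depend smoothly on $\chi\in L^2$. Put $g=\gamma q$, $\Gamma=1+g$ and $p=\gamma(2+g)$. From \eqref{eq:riccati},
\begin{equation}\label{eq:pq}
 p_y=\ka p-\chi\Gamma,\quad q_y=-\ka q+\bar\chi\Gamma,\quad 2g_y=\bar\chi p-\chi q,\quad pq=g(2+g).
\end{equation}
Define
\[
 \cI_\ka=2\int\bar\chi\gamma\,dy,\qquad\qquad \cH=K\int_K^\infty\Im\cI_\ka\,d\ka .
\]
These do not depend on the choice of frame. For large $\ka$, $\ka^2\Im\cI_\ka$ approximates the virial functional $\int\Im(\bar\chi\chi_y)$.

Let $p_0=(\ka-\pd_y)^{-1}\chi$, $q_0=(\ka+\pd_y)^{-1}\bar\chi$, and
\[
 M(y)=\int e^{-\ka|y'|/4}|\chi(y+y')|\,dy' .
\]

\begin{lemma}\label{lem:H}
We have $M^2\les1/\ka$ and $\int_0^\infty M(y)^2d\ka\les1$ for every $y$, and
\begin{equation}\label{eq:M}
 |\gamma|+|p|+|q|+|p_0|+|q_0|\les M,\qquad |2\gamma-p_0|+|p-p_0|+|q-q_0|\les M^3 .
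\end{equation}
Moreover $|\cH|\les K$, and the variation of $\cI_\ka$ is $\delta\cI_\ka=\int q\,\delta\chi+p\,\delta\bar\chi$.
\end{lemma}

\begin{proof}
The bounds on $M$ follow from the Cauchy--Schwarz inequality and from the boundedness of the Laplace transform on $L^2(\R^+)$. The integral forms of \eqref{eq:riccati} and \eqref{eq:pq} give \eqref{eq:M}, since $M(y+y')\le e^{\ka|y'|/4}M(y)$. As $\|M\|_{L^2}\les1/\ka$, we obtain, with the unitary Fourier transform,
\[
 \Im\cI_\ka=\Im\int\bar\chi p_0+O\Big(\int|\chi|M^3\Big)=\int\frac{\xi\,|\hat\chi(\xi)|^2}{\ka^2+\xi^2}\,d\xi+O(\ka^{-2}).
\]
Hence $|\cH|\les K$. Finally,
\[
 \delta\gamma_y=(\ka-\bar\chi\gamma)\delta\gamma-\tfrac12(\delta\chi+\gamma^2\delta\bar\chi),\qquad
 \bar\chi=q_y+(\ka-\bar\chi\gamma)q .
\]
So $2\int\bar\chi\,\delta\gamma=\int q(\delta\chi+\gamma^2\delta\bar\chi)$. Adding $2\int\gamma\,\delta\bar\chi$ gives the formula, because $2\gamma+\gamma^2q=p$.
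\end{proof}

\section{Global existence vs.\ blow up}
\label{sec:flow}

Let $u(t)\in\Sigma^\infty$ solve \eqref{eq:sm}, with energy at most $E_0$. The coordinate of $v_t$ is $i\tau$, where
\begin{equation}\label{eq:tau}
 \tau=e^{-y}\big(\psi_y+(1-a)\psi\big)=e^{-2y}(\chi_y-a\chi).
\end{equation}
For a suitable choice of the phase of $\hat e$ at each time, $\psi$ solves
\begin{equation}\label{eq:psi}
 i\psi_t=-\psi_{rr}-\frac{\psi_r}r+\Big(\frac{(1-a)^2}{r^2}+\frac{a_r}r+b\Big)\psi,
 \qquad b=\Re\int_r^\infty\bar\tau\Big(\psi+\frac\nu r\Big)dr ;
\end{equation}
see \cite{CSU} and \cite[Section 3]{GKT1}. Put $S=\frac12|\chi|^2+\Re(\bar\nu\chi)$. By \eqref{eq:ode}, $\Re\big((\bar\chi_y-a\bar\chi)(\chi+\nu)\big)=S_y$, and so
\[
 r^2b=-S+2\int_y^\infty e^{2(y-y')}S(y')\,dy' .
\]
Since $(1-a)^2+a_y=2(1-a)+\Re(\bar\nu\chi)$, equation \eqref{eq:psi} becomes
\begin{equation}\label{eq:chi}
 \chi_t=i\,\pd_y(e^{-2y}\chi_y)+ie^{-2y}\big(1+\tfrac12|\chi|^2-W\big)\chi ,
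\end{equation}
where $W=2(1-a)+2\int_y^\infty e^{2(y-y')}S\,dy'$ is bounded. The following combination is local:
\begin{equation}\label{eq:G}
 G:=2W-W_y=4(1-a)+2|\nu|^2+4\Re(\bar\nu\chi)+|\chi|^2 .
\end{equation}
Equation \eqref{eq:chi} is a weighted version of the one-dimensional cubic NLS. This leads to our main estimate, which is proved in Section~\ref{sec:lemmas}.

\begin{lemma}\label{lem:mono}
For $K$ large and $0\le t_*<T(u_0)$,
\[
 \cH(t_*)-\cH(0)\ \ge\ 2\int_0^{t_*}\cD\,dt-CK^{-1/2}\int_0^{t_*}\cA\,dt .
\]
\end{lemma}

To absorb the last term we need some information at the level of the map. Let $J\subset[y_0-5,y_0+5]$ be an interval and $\Phi\in H^1_0(J;\R^3)$. An integration by parts in \eqref{eq:tau} gives
\begin{equation}\label{eq:vt}
 \Big|\int\Phi\cdot v_t\Big|\les e^{-y_0}\|\Phi\|_{H^1}\min\big(\|\psi\|_{L^2(J)},\ \cD^{1/2}\big).
\end{equation}
From $a_t=\Re(i\bar\nu\tau)$ and \eqref{eq:ode} we get the local conservation of mass,
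\begin{equation}\label{eq:mass}
 a_t=e^{-2y}\pd_y(e^yj),\qquad j:=\Re(i\bar\nu\psi).
\end{equation}
For $\xi\in\R^3$ let
\[
 \vartheta_v(\xi)=(1+a)(\xi_1+i\xi_2)-w\,\xi_3,\qquad\mbox{and put}\quad \ell=\vartheta_v(\hat e).
\]
On the tangent plane, $\vartheta_v$ is $(1+a)^2$ times the differential of the stereographic projection $w/(1+a)$. So it is complex linear there, and $|\ell|=1+a$.

\begin{lemma}\label{lem:moment}
Let $\zeta$ be a smooth cut-off, equal to $1$ for small $r$ and to $0$ for large $r$. Then $P(t)=\int_0^\infty(1+a)w\,\zeta\,dr$ satisfies
\begin{equation}\label{eq:moment}
 P'=-i\int\zeta_y\,\ell\psi\,dy+2\int\big((1+a)\zeta-\zeta_y\big)wj\,dy+O\Big(\int|\zeta||\nu||\chi||\psi|\,dy\Big).
\end{equation}
\end{lemma}

\begin{proof}
Differentiating $\ell$ gives
\[
 \ell_y=a_y(\hat e_1+i\hat e_2)-w_y\hat e_3-(v_y\cdot\hat e)w .
\]
This is linear in $v_y$, with coefficients $O(|\nu|)$, and it equals $(1-a)\ell$ when $v_y=\bnu$. Hence $\ell_y=(1-a)\ell+O(|\nu||\chi|)$.

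We have $\pd_t[(1+a)w]=\vartheta_v(v_t)+2wa_t$. By \eqref{eq:tau}, the first term contributes $i\int\zeta\ell\,(\psi_y+(1-a)\psi)\,dy$ to $P'$. An integration by parts turns this into the first term of \eqref{eq:moment}, plus an admissible error. By \eqref{eq:mass}, the second term contributes $-2\int e^yj\,\pd_y(e^{-y}w\zeta)\,dy$. It remains to use $w_y=-aw+O(|\chi|)$ and $|j|\le|\nu||\psi|$.
\end{proof}

The quantity $\cD$ degenerates at a harmonic map which runs from $\hk$ back to $-\hk$. Such a bubble always has another one inside it, because $v(0)=-\hk$. For $m=1$ this configuration cannot last, as the next lemma shows.

\begin{lemma}\label{lem:life}
There are $\eta,T_0,c>0$, depending only on $E_0$, such that the following holds for all $K\ge\eta^{-2}$. If $n(y_0,t_0)\ge\eta$ and $\int_{t_0}^{t_1}\cD\,dt\le c$, then $t_1-t_0<T_0e^{2y_0}$, and $n(y_0,t)\ge\eta/2$ for $t\in[t_0,t_1]$.
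\end{lemma}

\begin{proof}
We choose first $\eta$ small, then $T_0$ large, and then $c$ small. Let $t,t'\in[t_0,t_1]$ and $|t-t'|\le T_0e^{2y}$. By \eqref{eq:vt}, $v(t)-v(t')$ is $O((T_0c)^{1/2})$ in $H^{-1}$ near $y$. It is bounded in $H^1$ there, so interpolation gives
\begin{equation}\label{eq:persist}
 \|v(t)-v(t')\|_{L^\infty[y-2,y]}\les(T_0c)^{1/8}.
\end{equation}
By \eqref{eq:cont}, the second claim of the lemma follows from the first.

Call $(y,t)$ {\it bad} if $n(y,t)\ge\eta$ and $[t,t+T_0e^{2y}]\subset[t_0,t_1]$. Suppose there is a bad point. Since $u$ is smooth, the bad points form a compact set, and we take one with the least $y$. After scaling and translating in time, it is $(0,0)$. By minimality, $n(y,0)<\eta$ for $y<0$, and $n(y,t)<\eta$ for $y\le-1$ and $0\le t\le T_0/2$. Together with \eqref{eq:persist} and \eqref{eq:cont}, this gives
\[
 n(y,t)\le2\eta\ \mbox{ for }y\le0,\qquad n(0,t)\ge\eta/2,\qquad\quad 0\le t\le T_0/2 .
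\]
Let $J=[-1,0]$. At these times Lemma~\ref{lem:coercive} yields
\begin{equation}\label{eq:inner}
 \int_{-\infty}^0(1-a)|\psi|^2+\|\psi-\psi_J\|_{L^2(J)}^2\les\cD+\eta^4 .
\end{equation}

Take $\zeta=1$ for $y\le-1$ and $\zeta=0$ for $y\ge0$ in Lemma~\ref{lem:moment}. By the Cauchy--Schwarz inequality and \eqref{eq:inner},
\[
 P'=F(t)+O(\cD^{1/2}+\eta^2),\qquad F:=-i\int\zeta_y\,\ell\psi=-i\int\zeta_y\,e^{-y}\vartheta_v(\bchi).
\]
By \eqref{eq:persist} and \eqref{eq:cont}, the oscillation of $F$ on $[0,T_0/2]$ is $O((T_0c)^{1/8})$.

Choose $t'\in[0,T_0/2]$ with $\cD(t')\le2c/T_0\le\eta^4$. At this time $\psi=\psi_J+O(\eta^2)$ in $L^2(J)$. Since $n(0,t')\approx\eta$, it follows that $|\psi_J|\approx\eta$. Then \eqref{eq:inner} gives $\int_J(1-a)\les\eta^2$, and so $\|v_y\|_{L^2(J)}\les\eta$. Hence $\ell$ is within $O(\eta)$ of a constant of modulus $2$ on $J$, and $|F(t')|\approx\eta$. But $|P|\les1$, so integration over $[0,T_0/2]$ gives
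\[
 \eta T_0\les1+T_0(T_0c)^{1/8}+(T_0c)^{1/2}+\eta^2T_0 .
\]
This is false for our choice of constants. So there is no bad point.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{thm:bound}.}
Fix $t_*<T(u_0)$. For each integer $l$, let $S_l$ be the closed set of $t\in[0,t_*]$ such that $n(y,t)\ge\eta$ for some $y\in[l,l+1]$. Apply Lemma~\ref{lem:coercive} with $y_0$ equal to the first point where $n=\eta$, or with $y_0\to\infty$ if there is none. This gives
\begin{equation}\label{eq:AD}
 \cA(t)\les\cD(t)+\sum_le^{-2l}\mathbf{1}_{S_l}(t).
\end{equation}

Cover $S_l$ by successive intervals with disjoint interiors. Each starts at the first available point of $S_l$, and stops when the integral of $\cD$ over it reaches $c$, or at $t_*$. By Lemma~\ref{lem:life}, such an interval has length at most $T_0e^{2l+2}$, and $\|\chi\|_{L^2[l-1,l+1]}\ge\eta/2$ throughout it. Since $\chi$ is bounded in $L^2$, each time lies in $O(1)$ of the intervals, counting all $l$. Their total number is therefore $O(1+\int_0^{t_*}\cD)$. Now \eqref{eq:AD}, Lemma~\ref{lem:mono} and Lemma~\ref{lem:H} give
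\[
 \int_0^{t_*}\cA\,dt\les1+\int_0^{t_*}\cD\,dt\les K+K^{-1/2}\int_0^{t_*}\cA\,dt .
\]
Fix $K$ large enough to absorb the last term, and recall that $\cN\les\cA$. $\Box$

\medskip

We turn to the effect of a long wave. Fix a complex-valued $f\in C_c^\infty([0,\infty))$ which is a multiple of $r$ near $0$. Define $\varphi$ by $e^{i\theta}\varphi(r,t)=e^{it\Delta}(e^{i\theta}f)$. We can arrange that
\begin{equation}\label{eq:normal}
 2i\int_0^1\varphi_r(0,t)\,dt=1 .
\end{equation}
Indeed, if $f'(0)\ne0$, the integral over a short time interval is not zero, and we rescale $f$ and multiply it by a constant. From now on, constants may depend on $f$.

\begin{proposition}\label{prop:response}
Consider a sequence of numbers $\e\to0^+$, and a corresponding sequence of global solutions $u$ in $\Sigma^\infty$ with energy at most $E_0$. Assume that, along the sequence,
\[
 \|u(0)-\hk\|_{L^2(\R^2)}=O(\e),\qquad\int_0^\infty\cN(u(t))\,dt=O(\e^2),
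\]
and $\int_0^{r_0}|w(r,0)-\e f(r)|\,dr=o(\e)$ for every $r_0$. Then, for all but finitely many terms, the curve $v(\cdot,1)$ omits the point $(-1,0,0)$.
\end{proposition}

We first deduce the main theorem from this proposition, and prove the proposition afterwards.

\medskip
\noindent{\bf Proof of Theorem~\ref{thm:main}.}
By cutting off $u_0-\hk$ at a large radius, convolving with a radial mollifier and projecting to $\Sp^2$, we may assume $u_0\in\Sigma^\infty$. Suppose that every $\tilde u_0\in\Sigma^\infty$ in the ball \eqref{eq:ball} gives a global solution. Let $E_0$ bound the energy on this ball.

\step{Step 1: the perturbations.}
For $z=z_1+iz_2\in\C$, let $\Omega(z)\in SO(3)$ be the exponential of the antisymmetric matrix $\xi\mapsto(z_1\xi_3,\,z_2\xi_3,\,-z_1\xi_1-z_2\xi_2)$. Then $\Omega(e^{i\theta}z)=e^{\theta R}\Omega(z)e^{-\theta R}$, and the horizontal part of $\Omega(z)\hk$ is $z+O(|z|^3)$. Fix a small $\e>0$. For $\mu\ge1$ and $\sigma\in\C$ with $|\sigma|\le1$, put
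\[
 \Omega^{\mu,\sigma}(x)=\Omega\big(\e\sigma e^{i\theta}f(r/\mu)\big).
\]
Multiplication by $\Omega^{\mu,\sigma}$ preserves $\Sigma^\infty$.

Let $U\in\Sigma^\infty$ and let $\mu\to\infty$. Then $(\Omega^{\mu,\sigma}-I)(U-\hk)\to0$ in all Sobolev norms. The function $(\Omega^{\mu,\sigma}-I)\hk$ is $O(\e)$ in $L^\infty\cap\dot H^1$. It tends to $0$ locally uniformly, weakly in $\dot H^1$, and in $\dot H^l$ for $l\ge2$. So, uniformly in $\sigma$,
\begin{align*}
 \|\nabla(\Omega^{\mu,\sigma}U-u_0)\|_{H^k}^2&\le\|\nabla(U-u_0)\|_{H^k}^2+C\e^2+o(1),\\
 \|\Omega^{\mu,\sigma}U-u_0\|_{L^\infty}&\le\max\big(\|U-u_0\|_{L^\infty},\,C\e\big)+o(1).
\end{align*}
Hence there is $c_0>0$, independent of $\e$, with the following property. Starting from $u_0$, we may apply $N=\lfloor c_0\e^{-2}\rfloor$ such perturbations in succession without leaving the ball, provided each $\mu$ is large enough in terms of the previous choices.

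\step{Step 2: a quiet base point.}
Start with $U=u_0$. Suppose there are arbitrarily large $\mu$ for which $\cQ(\Omega^{\mu,\sigma}U)>\cQ(U)+2C_*/N$ for some $\sigma$. Then replace $U$ by such a perturbation, with $\mu$ large, and repeat. By Theorem~\ref{thm:bound} the process stops after at most $N/2$ steps. We obtain $U\in\Sigma^\infty$ such that, for all large $\mu$ and all $|\sigma|\le1$, the map $\Omega^{\mu,\sigma}U$ lies in the ball and
\begin{equation}\label{eq:greedy}
 \cQ(\Omega^{\mu,\sigma}U)\le\cQ(U)+2C_*/N .
\end{equation}

Let $u^*$ and $u^{\mu,\sigma}$ be the solutions with data $U$ and $\Omega^{\mu,\sigma}U$. Choose $t_1$ with $\int_{t_1}^\infty\cN(u^*)\,dt\le\e^2$. On $[0,t_1]$, the map $\Omega^{\mu,\sigma}u^*$ solves \eqref{eq:sm} with an error which is $O(1/\mu)$ in $H^1(\R^2)$. By Lemma~\ref{lem:stab} below,
\begin{equation}\label{eq:early}
 \sup_{|\sigma|\le1}\ \sup_{0\le t\le t_1}\|u^{\mu,\sigma}-\Omega^{\mu,\sigma}u^*\|_{H^1(\R^2)}\to0\qquad\mbox{as }\mu\to\infty .
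\end{equation}
In particular, for $t\le t_1$ the profiles converge to that of $u^*$ in $H^1_{loc}(dy)$. So the functions $\psi$ converge in $L^2_{loc}$, up to a phase. By Fatou's lemma, $\int_0^{t_1}\cN(u^{\mu,\sigma})\ge\int_0^{t_1}\cN(u^*)-\e^2$ for large $\mu$, uniformly in $\sigma$. With \eqref{eq:greedy} this gives
\begin{equation}\label{eq:late}
 \int_{t_1}^\infty\cN(u^{\mu,\sigma})\,dt\le2C_*/N+2\e^2\le C\e^2,
\end{equation}
where $C$ does not depend on $\e$.

\step{Step 3: the loop at a late time.}
For $\sigma=e^{i\beta}$ consider the rescaled solution
\[
 \tilde u(x,t)=e^{-\beta R}u^{\mu,\sigma}(\mu x,\,t_1+\mu^2t).
\]
By \eqref{eq:early}, $\tilde u(0)\to\Omega(\e e^{i\theta}f)\hk$ in $L^2(\R^2)$ as $\mu\to\infty$, uniformly in $\sigma$. These maps are bounded, so their profiles also converge in $L^1([0,r_0],dr)$ for each $r_0$. If $\mu=\mu(\e)$ is large enough, it follows from \eqref{eq:late} that the hypotheses of Proposition~\ref{prop:response} hold along any sequence $\e\to0$, for any choice of $\sigma=\sigma(\e)$.

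We can therefore fix $\e$ and $\mu$ so that the profiles $V(\sigma,\cdot)$ of the maps $u^{\mu,\sigma}(t_1+\mu^2)$ satisfy
\begin{equation}\label{eq:omit}
 e^{-\beta R}V(e^{i\beta},r)\ne(-1,0,0)\qquad\mbox{for all }\beta\mbox{ and }r .
\end{equation}

\step{Step 4: the contradiction.}
By Lemma~\ref{lem:stab}, $u^{\mu,\sigma}(t_1+\mu^2)-\hk$ depends continuously on $\sigma$ in $H^1(\R^2)$. Then $w$ is continuous in $\sigma$ with values in $H^1(dy)\subset L^\infty$. The component $a$ is continuous locally uniformly in $y$, and it is determined by $w$ near the two ends. So $V$ is continuous on $\{|\sigma|\le1\}\times[0,\infty]$, with $V(\sigma,0)=-\hk$ and $V(\sigma,\infty)=\hk$.

The restriction of $V$ to $|\sigma|=1$ thus defines a map from the suspension of the circle, which is a $2$-sphere, to $\Sp^2$. Shrinking the circle in the disc deforms it to a map which depends only on $r$. So it has degree $0$.

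On the other hand, $\Sp^2\setminus\{(-1,0,0)\}$ is homeomorphic to a plane and contains the curve $h$. By \eqref{eq:omit}, $e^{-\beta R}V(e^{i\beta},r)$ is homotopic to $h(r)$ with fixed ends. So our map is homotopic to $e^{\beta R}h(r)$, which is a homeomorphism of spheres and has degree $\pm1$. This is a contradiction. $\Box$

\medskip
\noindent{\bf Proof of Proposition~\ref{prop:response}.}
Constants may now depend on those in the hypotheses. All $o(\cdot)$ terms refer to $\e\to0$ and are uniform in $t$. Conservation of mass gives
\begin{equation}\label{eq:smallmass}
 \int_0^\infty(1-a)\,r\,dr\les\e^2 .
\end{equation}

\step{Step 1: bounds at each time.}
Let $J$ be an interval of length $2$ centered at $y$. We claim that
\begin{align}
 \|\psi\|_{L^2(J)}^2&\les e^{-2y-2d}+(1+d)\cN\qquad\mbox{for all }y\in\R,\ d\ge0,\label{eq:a}\\
 \|\psi\|_{L^2(J)}^2&\les\e^2+\jy\,\cN\qquad\mbox{for }y\le3 .\label{eq:b}
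\end{align}
The first bound follows from \eqref{eq:chain} and $\|\chi\|_{L^2}\les1$. For the second, take an interval $J'$ at $y=0$ so short that the frame varies on it by at most $1/4$. Its length depends only on $E_0$. Let $\Phi\ge0$ be a bump function on $J'$. Then $|\int\Phi\bchi|\les\e$, by \eqref{eq:smallmass} and an integration by parts. Since $\psi=\psi_{J'}+O(\cN^{1/2})$ in $L^2(J')$, it follows that $|\psi_{J'}|\les\e+\cN^{1/2}$. Now use \eqref{eq:chain}. In particular,
\begin{equation}\label{eq:chiloc}
 \|\chi\|_{L^2(-\infty,1]}\les\e+\cN^{1/2}.
\end{equation}

Let $\Phi\in H^2_0(J)$ have norm $1$. Then $|\int\Phi\bchi|\les e^y\|\psi\|_{L^2(J)}$. By \eqref{eq:vt} and $\bchi=v_y+av-\hk$, the time derivative of $\int\Phi\bchi$ is $O(e^{-y}\|\psi\|_{L^2(J)})$. Therefore
\[
 \Big|\int\Phi\,\bchi(t)\Big|^2\les\int_t^{t+e^{2y}}\|\psi\|^2_{L^2(J)}\,dt' .
\]
By \eqref{eq:b}, this gives
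\begin{equation}\label{eq:weak}
 \Big|\int\Phi\,\bchi(t)\Big|\les\e\,\jy^{1/2}\|\Phi\|_{H^2}\qquad\mbox{for }y\le3 .
\end{equation}
By \eqref{eq:a} with $d=|\log\e|$, the same integral is $O(\e|\log\e|^{1/2}\|\Phi\|_{H^2})$ for all $y$. The indicator function of an interval can be approximated within $O(\rho^{1/2})$ in $L^2$ by a function of $H^2$ norm $O(\rho^{-3/2})$. Taking $\rho=\e^{1/2}$, we find $\sup n\les\e^{1/5}$ at all times.

So Lemma~\ref{lem:close} applies. If $r=s$ is any point at which $v(t)$ lies on the equator, then $v(t)$ is within $o(1)$ of a harmonic profile of scale $s$, and
\begin{equation}\label{eq:tail}
 |w|\les(s/r)^{1/2}+\e^{1/5}\qquad\mbox{for }r\ge s .
\end{equation}
Since $\int_0^\infty(1-h_3)\,r\,dr=\infty$, \eqref{eq:smallmass} forces $s=o(\e)$.

\step{Step 2: the linear limit.}
For fixed $\rho>0$ we have $\sup_{r\ge\rho\e}|w|=o(1)$. Splitting the integral at $r=\rho\e$ and using \eqref{eq:smallmass}, we get $\int_0^\infty(1-a)|w|\,dr\les\rho\e+o(\e)$. As $\rho$ is arbitrary,
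\begin{equation}\label{eq:cubic}
 \int_0^\infty(1-a)|w|\,dr=o(\e).
\end{equation}
We have $|\nabla u|\les|\psi|+|w|/r$, and $\int_0^{r_0}(1-a)|\psi|\,r\,dr\les r_0\,\e\,\cN^{1/2}$. Hence, for each $r_0$,
\begin{equation}\label{eq:flux}
 \int_0^1\int_{|x|\le r_0}(1-a)|\nabla u|\,dx\,dt=o(\e).
\end{equation}

The function $z=u_1+iu_2=e^{i\theta}w$ solves
\[
 z_t=i\Delta z-i\,\mathrm{div}\big((1-a)\nabla z+z\nabla a\big),
\]
and the vector field in parentheses is $O((1-a)|\nabla u|)$. So $z/\e$ is bounded in $L^\infty_tL^2_x$, and it solves the free Schr\"odinger equation up to the divergence of a term tending to $0$ in $L^1_tL^1_{loc}$. Bounded $L^2$ solutions of the free equation are determined by their data. It follows that
\begin{equation}\label{eq:limit}
 w(t)/\e\to\varphi(t)\quad\mbox{weakly in }L^2(r\,dr),\qquad0\le t\le1 .
\end{equation}

\step{Step 3: a slowly varying length scale.}
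Fix a large number $A$. Let $\beta_1$ be a smooth convex function which vanishes on $(-\infty,1]$ and has slope $1$ on $[2,\infty)$. Put $\beta_A(x)=A^{-2}\beta_1(A^2x)$. Let $\beta_0\ge0$ be a bump function on $(-\frac12,\frac12)$. Define $C^1$ functions $\la(t)$ and $\alpha(t)$ by
\[
 c_A\la^2=\int_0^\infty\beta_A(1-a)\,r\,dr,\qquad \alpha=\arg\int_0^\infty\beta_0(a)\,w\,dr ,
\]
where $c_A=\int_0^\infty\beta_A(1-h_3)\,r\,dr\approx\log A$. By Step 1, $\|v-h^{\la,\alpha}\|_{L^\infty}=o(1)$ and $\la=o(\e)$.

Where $r\approx\la$ we have $1-a\approx1$, so $\|\psi\|_{L^2(r\approx\la)}^2\les\cN$. By \eqref{eq:vt}, $\la|\alpha'|\les\cN^{1/2}$. By \eqref{eq:mass},
\[
 2c_A\la\la'=-\int\beta_A''(1-a)\,a_y\,rj\,dy .
\]
On the support of the integrand we have $r\approx A\la$, $|\beta_A''|\les A^2$, $|a_y|\les A^{-2}+A^{-1}|\chi|$ and $|j|\les A^{-1}|\psi|$. So the integrand is $O(\la|\psi|+A^2\la^2|\psi|^2)$. By \eqref{eq:chain}, $\|\psi\|^2_{L^2(r\approx A\la)}\les\cN\log A$. Hence $|\la'|\les(\cN/\log A)^{1/2}+A^2\la\,\cN$, and
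\begin{equation}\label{eq:params}
 \int_0^1|\la'|\,dt\les\frac\e{\sqrt{\log A}}+o(\e),\qquad\int_0^1\la|\alpha'|\,dt\les\e .
\end{equation}

\step{Step 4: the second term of \eqref{eq:moment}.}
Fix a cut-off $\zeta\ge0$ with $\zeta=1$ for $r\le1$ and $\zeta=0$ for $r\ge2$. We claim that
\begin{equation}\label{eq:T}
 \int_0^1\cT\,dt=o(\e),\qquad\mbox{where}\quad\cT=\int\big((1+a)\zeta-\zeta_y\big)wj\,dy .
\end{equation}
Fix a large $D$. Choose $B\in C_c^\infty(0,\infty)$ with $0\le B\le(1+h_3)h_1$, and with equality on the right for $|\log r|\le D$. By \eqref{eq:ode},
\[
 \int_{y_1}^{y_2}|\nu|^2\le2\big(a(y_2)-a(y_1)\big)+\int_{y_1}^{y_2}|\chi|^2 .
\]
With \eqref{eq:chiloc}, this shows that the $L^2$ norm of $\nu$ on $\{y\le1,\ |y-\log\la|\ge D\}$ is $O(e^{-D}+o(1)+\cN^{1/2})$. Also $\|j\|_{L^2}\les\cN^{1/2}$. On $|y-\log\la|\le D$ we have $(1+a)w=e^{i\alpha}B(r/\la)+o(1)$. Therefore
\begin{equation}\label{eq:T1}
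 \int_0^1\Big|\cT-e^{i\alpha}\int B(r/\la)\,j\,dy\Big|\,dt\les e^{-D}\e+o(\e).
\end{equation}

Put $m(r,t)=\int_0^r(1+a)\,r'dr'$. Then $m\le r^2$, and $m_t=rj$ by \eqref{eq:mass}. Let
\[
 \tilde\la(t)=\int_0^\infty B(r/\la)\,m\,\frac{dr}{r^2}.
\]
Then $\tilde\la=(c_B+o(1))\la$, for a constant $c_B$ depending only on $B$. Differentiating, we find
\[
 \int B(r/\la)\,j\,dy=(\tilde\la-c_B\la)'+O_D(|\la'|).
\]
Multiply by $e^{i\alpha}$, integrate by parts in time, and use \eqref{eq:params}. With \eqref{eq:T1} this yields
\[
 \limsup\,\frac1\e\Big|\int_0^1\cT\,dt\Big|\les e^{-D}+\frac{C_D}{\sqrt{\log A}} .
\]
Letting $A\to\infty$ and then $D\to\infty$ proves \eqref{eq:T}.

\step{Step 5: the moment at time $1$.}
Integrate \eqref{eq:moment} over $[0,1]$. By \eqref{eq:chiloc}, its last term contributes $O(\e^2)$. For the first term, note that $\vartheta_v(\bnu)=-(1+a)w$, so that
\[
 \ell\psi=(1+a)\Big(w_r+\frac wr\Big)-wa_r=2\Big(w_r+\frac wr\Big)+O\big((1-a)|\nabla u|\big).
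\]
By \eqref{eq:flux}, \eqref{eq:limit} and \eqref{eq:T},
\[
 P(1)-P(0)=-2i\e\int_0^1\int_0^\infty\zeta_r\Big(\varphi_r+\frac\varphi r\Big)dr\,dt+o(\e).
\]
The free wave solves $\varphi_t=i(\varphi_r+\varphi/r)_r$, and hence
\[
 \frac d{dt}\int_0^\infty\varphi\,\zeta\,dr=-2i\varphi_r(0,t)-i\int_0^\infty\zeta_r\Big(\varphi_r+\frac\varphi r\Big)dr .
\]
By \eqref{eq:cubic}, $P=2\int w\zeta\,dr+o(\e)$. Using \eqref{eq:normal} and the hypothesis on $w(\cdot,0)$, we obtain
\[
 \int_0^\infty w(r,1)\,\zeta\,dr=\e\Big(1+\int_0^\infty\varphi(r,1)\,\zeta\,dr\Big)+o(\e).
\]
Let $0<\rho<1$ and $\zeta_\rho(r)=\zeta(r/\rho)$. The function $\zeta-\zeta_\rho$ vanishes near the origin, so \eqref{eq:limit} applies to it. Since $\varphi=O(r)$, we conclude that
\begin{equation}\label{eq:final}
 \int_0^\infty w(r,1)\,\zeta_\rho\,dr=\e\big(1+O(\rho^2)\big)+o(\e).
\end{equation}

\step{Step 6: the phase of the bubble.}
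Suppose that, along a subsequence, $v(s,1)=(-1,0,0)$ for some $s$. Then $v(\cdot,1)=h^{s,\pi}+o(1)$. Put $\Lambda(r)=\int_r^\infty\zeta_\rho(r')\,dr'/r'$. It is non-increasing, vanishes for $r\ge2\rho$, and is $O(\jy)$. Since $(rw)_y=r\big((1-a)w+\bchi_1+i\bchi_2\big)$, an integration by parts gives
\[
 \int_0^\infty w\,\zeta_\rho\,dr=\int_0^\infty\Lambda\,(1-a)w\,dr+\int_0^\infty\Lambda\,(\bchi_1+i\bchi_2)\,dr .
\]
By a partition of unity in $y$ and \eqref{eq:weak}, the last integral is $O(\e\rho^{1/2})$.

Fix a large $A$, and split the first integral into three parts. We have $\Lambda(s)\to\infty$ and $|\Lambda(r)-\Lambda(s)|\les|\log(r/s)|$. So the part $r\le As$ equals
\[
 -s\Lambda(s)\Big(\int_0^A(1-h_3)h_1\,dr+o(1)\Big).
\]
For $r\ge As$ we have $1-a\le|w|^2$. By \eqref{eq:tail}, the part $As\le r\le\e^{1/2}$ is
\[
 O\big(A^{-1/2}s\Lambda(s)+\e^{11/10}|\log\e|\big).
\]
By \eqref{eq:smallmass}, the part $r\ge\e^{1/2}$ is $O(\e^{3/2}|\log\e|)$. If $A$ is large, the negative first part dominates the term $A^{-1/2}s\Lambda(s)$. Hence
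\[
 \Re\int_0^\infty w(r,1)\,\zeta_\rho\,dr\le C\rho^{1/2}\e+o(\e).
\]
For small $\rho$ this contradicts \eqref{eq:final}. $\Box$

\section{Technical lemmas}
\label{sec:lemmas}

It remains to prove Lemma~\ref{lem:mono}, and the stability estimate used in the proof of Theorem~\ref{thm:main}.

\subsection{The flux of the determinant}

\begin{lemma}\label{lem:flux}
Along a solution in $\Sigma^\infty$, and for $\ka\ge K$,
\[
 \frac{d}{dt}\cI_\ka=2i\int e^{-2y}F_\ka\,dy,\qquad F_\ka=\frac{p_yq_y-\ka^2g^2}{\Gamma}+(G-2)\,g .
\]
\end{lemma}

\begin{proof}
As $y\to-\infty$, the functions $\chi$, $p$, $q$ and their first derivatives are $O(e^{3y})$. As $y\to+\infty$, $\psi$ and $\psi_r$ tend to $0$, while $p$, $q$ and $W$ are bounded. So the integrations by parts below produce no boundary terms. By Lemma~\ref{lem:H}, \eqref{eq:chi} and $q\chi-p\bar\chi=-2g_y$,
\[
 \frac1i\frac d{dt}\cI_\ka=-\int e^{-2y}\Big[q_y\chi_y-p_y\bar\chi_y+|\chi|^2g_y+2(1-W)g_y\Big].
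\]
By \eqref{eq:pq},
\begin{align*}
 q_y\chi_y-p_y\bar\chi_y&=-\ka(q\chi_y+p\bar\chi_y)+\Gamma(|\chi|^2)_y,\\
 q\chi_y+p\bar\chi_y&=(q\chi+p\bar\chi-2\ka g)_y .
\end{align*}
So the first three terms in the bracket add up to $-\pd_yH$, where
\[
 H=\ka(q\chi+p\bar\chi)-2\ka^2g-\Gamma|\chi|^2 .
\]
Integrating by parts, and recalling \eqref{eq:G}, we get
\[
 \frac1i\frac d{dt}\cI_\ka=2\int e^{-2y}\big[H+(G-2)g\big].
\]
Finally, \eqref{eq:pq} gives $p_yq_y=-\ka^2g(2+g)+\ka\Gamma(q\chi+p\bar\chi)-\Gamma^2|\chi|^2$. Thus $\Gamma H=p_yq_y-\ka^2g^2$.
\end{proof}

\subsection{Positivity of the flux}

\noindent{\bf Proof of Lemma~\ref{lem:mono}.}
Let $G^\flat$ be the expression \eqref{eq:G} with $\chi$ replaced by $X$, so that $|G^\flat|\les\omega$. Write
\begin{equation}\label{eq:split}
 F_\ka=(p_{0,y}\,q_{0,y}-p_0q_0)+\ka^{-2}|X|^2\big(\tfrac12G^\flat-\tfrac14|X|^2\big)+\mathrm{Err}_\ka .
\end{equation}
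By Lemma~\ref{lem:flux}, we must estimate $2K\int_K^\infty\Re\int e^{-2y}F_\ka\,dy\,d\ka$ from below. The computations which follow show that the $\ka$-integral converges absolutely, locally uniformly in time. This justifies its exchange with the time integral.

\step{Step 1: the main terms.}
Put $\tilde p=e^{-y}p_0=(\ka-1-\pd_y)^{-1}\psi$ and $\tilde q=e^{-y}q_0=(\ka+1+\pd_y)^{-1}\bar\psi$. Then
\[
 \int e^{-2y}(p_{0,y}\,q_{0,y}-p_0q_0)=\int\tilde p_y\tilde q_y=\int\frac{\xi^2|\hat\psi|^2}{(\ka-i\xi)^2-1}\,d\xi .
\]
The $\ka$-integral is absolutely convergent because $\psi\in H^1$. Moreover,
\[
 \Re\int_K^\infty\frac{d\ka}{(\ka-i\xi)^2-1}=\frac14\log\frac{(K+1)^2+\xi^2}{(K-1)^2+\xi^2}\ge\frac K{K^2+1+\xi^2}.
\]
By the definition of $Y$ and $Z$,
\[
 \int\frac{K^2\xi^2}{K^2+\xi^2}|\hat\psi|^2d\xi=\int|Y_y|^2+K^2|Z|^2 .
\]
So the first two terms of \eqref{eq:split} contribute at least
\[
 \int2|Y_y|^2+2K^2|Z|^2+\Big(4(1-a)+2|\nu|^2+4\Re(\bar\nu X)+\tfrac12|X|^2\Big)|Y|^2\ -\ 2K^{-2}\cA .
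\]
By \eqref{eq:square} with $y_0=\infty$, the integral here equals $2\cD-2\int\Re(\bar\nu(\chi-X))|Y|^2$. The last term is at most $2\int|X||Y||Z|\les\cA/K$ in modulus.

\step{Step 2: a pointwise bound for the error.}
Let $\mathfrak M$ be the Hardy--Littlewood maximal operator, and put
\[
 \Theta=e^y\big(K^{-1}\mathfrak M(Y_y)+\mathfrak M(Z)\big),\qquad L=|X|+\Theta,\qquad\Pi=\Theta+|X|/\ka .
\]
By the maximal inequality,
\begin{equation}\label{eq:Theta}
 \int e^{-2y}\Theta^2\les\cA/K^2 .
\end{equation}
We have $\chi(y+y')=e^{y+y'}\big(Y(y)+\int_y^{y+y'}Y_y+Z(y+y')\big)$. Averaging in $y'$ against the exponential kernels shows that, almost everywhere,
\[
 \ka M\les L,\qquad|\chi-X|\le\Theta,\qquad|\ka p_0-X|+|\ka q_0-\bar X|\les\Pi .
\]
Since $M^2\les1/\ka$, we also have $M^2L\les L/\ka\le\Pi\le L$.

By \eqref{eq:M} and \eqref{eq:pq}, $|g|\les M^2$ and
\[
 |p_y-p_{0,y}|=|\ka(p-p_0)-\chi g|\les M^2L .
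\]
Since $p_{0,y}=\ka p_0-\chi$, it follows that
\[
 |p_y|+|p_{0,y}|+|\ka p-X|\les\Pi .
\]
The same bounds hold for $q$, with $\bar X$ in place of $X$. Using $2g=pq+O(M^4)$, we deduce
\begin{align*}
 |p_yq_y/\Gamma-p_{0,y}\,q_{0,y}|+|2g-p_0q_0|+\ka^2|g|^3&\les M^2L\Pi,\\
 \big|\,2\ka^2g-|X|^2\big|&\les L\Pi .
\end{align*}
Put $\Xi=M^2+\omega/\ka^2$. The last two bounds give
\[
 \Big|\frac{\ka^2g^2}\Gamma-\frac{|X|^4}{4\ka^2}\Big|+|G^\flat|\,\Big|g-\frac{|X|^2}{2\ka^2}\Big|\les\Xi L\Pi .
\]
Finally,
\[
 |G-G^\flat||g|\les M^2(|\nu|+L)\Theta\les\Xi L\Pi,
\]
because $M^2|\nu|\les LM\omega^{1/2}/\ka\les L\,\Xi$. We have now accounted for every term in $\mathrm{Err}_\ka$, and so
\[
 |\mathrm{Err}_\ka|\les\Xi L\Pi\les\Xi\big(\Theta^2+|X|\Theta+|X|^2/\ka\big).
\]

\step{Step 3: integration of the error.}
By Lemma~\ref{lem:H} and \eqref{eq:X}, $\int_K^\infty\Xi\,d\ka\les1$. We also have $\Xi\les(\omega+\Theta^2)/\ka^2$. Combining the two through the Cauchy--Schwarz inequality, we get
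\[
 \int_K^\infty\Xi\,d\ka\les\int_K^\infty\Xi^{1/2}\,\frac{\omega^{1/2}+\Theta}\ka\,d\ka\les K^{-1/2}(\omega^{1/2}+\Theta).
\]
We use the first of these three bounds for the term $\Theta^2$, the second for $|X|^2/\ka$, and the third for $|X|\Theta$. Since $|X|^2\les K$, the result is
\[
 K\int_K^\infty|\mathrm{Err}_\ka|\,d\ka\les K\Theta^2+K^{1/2}\omega^{1/2}|X|\,\Theta+K^{-1}\omega|X|^2 .
\]
Now $\int e^{-2y}\omega|X|^2=\int\omega|Y|^2\le\cA$. So by \eqref{eq:Theta}, the integral of the right side against $e^{-2y}dy$ is $O(K^{-1/2}\cA)$. Together with Step 1, this proves the lemma. $\Box$

\subsection{A stability estimate}

The following estimate is of the type used to prove uniqueness in \cite{SSB}. It requires no bound on the derivatives of $u$. All norms in it are taken over $\R^2$.

\begin{lemma}\label{lem:stab}
Let $u$ and $U$ be maps into $\Sp^2$ with $u-\hk$ and $U-\hk$ in $C^1([0,T];H^k)$ for all $k$. Suppose that $u$ solves \eqref{eq:sm}, and that $U_t=U\times\Delta U+F$. Then
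\[
 \sup_{[0,T]}\|u-U\|_{H^1}\le C\big(\|u(0)-U(0)\|_{H^1}+\|F\|_{L^1_tH^1}\big),
\]
where $C$ depends only on $T$ and $\sup_t\|\nabla U\|_{W^{2,\infty}}$.
\end{lemma}

\begin{proof}
The difference $\xi=u-U$ solves $\xi_t=u\times\Delta\xi+\xi\times\Delta U-F$. Pair this equation with $\xi$ and with $-\Delta\xi$, and integrate by parts. Summing over $l=1,2$, we get
\begin{align*}
 \frac12\frac d{dt}\|\xi\|_{L^2}^2&=-\int\xi\cdot(\pd_lU\times\pd_l\xi+F)\,dx,\\
 \frac12\frac d{dt}\|\nabla\xi\|_{L^2}^2&=\int\pd_l\xi\cdot(\xi\times\pd_l\Delta U-\pd_lF)\,dx .
\end{align*}
The lemma follows from Gronwall's inequality.
\end{proof}

\end{document}
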